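\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{defn}{Definition}

\newcommand{\opt}{\textsl{opt}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ex}{\operatorname{ex}}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\Cin}{C_{\mathrm{in}}}
\newcommand{\Cout}{C_{\mathrm{out}}}

\begin{document}

\title{Augmenting an Arbitrary Graph to Large Edge Connectivity:\\
A $1.495$-Approximation Algorithm}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Given an arbitrary graph and a set of extra edges, called links, we want the
fewest links that make the graph $k$-edge connected. This is the $k$-edge
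connected spanning subgraph problem ($k$-ECSS) with zero-one costs. We give a
randomized $1.495$-approximation algorithm for all $k$ above an absolute
constant, with $k$ part of the input. The best guarantee in the literature
is~$2$. The result extends to link costs in any fixed interval $[1,W]$. For
such costs it also gives a guarantee below $\frac32$ for connectivity
augmentation by one, for every $k$.

The algorithm rounds a fractional solution or finds a valid inequality that
cuts it off. It reduces the problem to well-structured instances and groups
the small deficient sets into clusters. The directed covers of a cluster form a
network flow problem, which yields two complementary ways of covering the
clusters. All other cuts are then covered at negligible cost.

\medskip\noindent
{\bf Keywords}: approximation algorithms, bidirected flows, connectivity
augmentation, forest augmentation problem, $k$-edge connected graph,
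near-minimum cuts, network design.
\end{abstract}

\section{Introduction}\label{s:intro}

The minimum-cost $k$-edge connected spanning subgraph problem ($k$-ECSS) asks
for a cheapest network that survives any $k-1$ edge failures. Arborescence
packing \cite{KV} and iterative rounding \cite{Jain} both give an approximation
guarantee of~$2$. Much of the research in network design aims at going
below~$2$.

Cheriyan, Dippel, Grandoni, Khan and Narayan \cite{MAP} single out zero-one
costs as an obstacle to this aim. The edges of cost zero are an existing
network, and we must add as few of the other edges as possible. For $k=2$ this
is the Forest Augmentation Problem (FAP). They obtain a guarantee of $\frac74$
for the Matching Augmentation Problem (MAP), where the existing network is a
matching. They also explain why the methods for the Tree Augmentation Problem
(TAP) do not apply: those methods need a connected existing network.

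We allow \emph{any} existing network, and we show that for large $k$ one can
go below~$2$ and even below~$\frac32$. The input is a loop-free $k$-edge
connected multi-graph $G=(V,Z\cup L)$. The \emph{zero-edges} $Z$ are free, and
each \emph{link} $e\in L$ has a rational cost $c_e\in[1,W]$. A \emph{solution}
is a set $F\subseteq L$ such that $(V,Z\cup F)$ is $k$-edge connected; no edge
may be duplicated. Let $\opt$ be the minimum cost of a solution. Zero-one costs
are the case $W=1$.

\begin{theorem}\label{thm:main}
For every $W\ge1$ there are an integer $k_0$ and a randomized polynomial-time
algorithm that, given any $k\ge k_0$ and any instance of $k$-ECSS with costs in
$\{0\}\cup[1,W]$, returns a solution of expected cost at most $1.495\,\opt$.
\end{theorem}

The \emph{connectivity augmentation problem} is the special case where $(V,Z)$
is $(k-1)$-edge connected. Here no assumption on $k$ is needed.

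\begin{corollary}\label{cor:cap}
For every fixed $W$, connectivity augmentation with link costs in $[1,W]$ has a
randomized $1.495$-approximation algorithm, for all $k$.
\end{corollary}

The constant $k_0$ and the exponent of the running time depend only on $W$, but
they are enormous. Our results do not cover FAP or MAP, where $k=2$, nor do they
cover unbounded costs.

\subsection{Previous literature \& possible approaches}

For $k=2$, Grandoni, Jabal Ameli and Traub \cite{GJT} give a guarantee slightly
below~$2$ for FAP, and Alimi and M\"omke \cite{AM} give $\frac32$ for MAP.
Hommelsheim and Kollenberg \cite{HK} go below~$2$ for costs in $[1,W]$, without
zero-edges. For $k\ge3$ we know of no publication with a guarantee below~$2$ for
zero-one costs.

More is known when the connectivity has to rise by only one. Traub and
Zenklusen \cite{TZ} give $\frac32+\eps$ for connectivity augmentation with
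arbitrary costs. Smaller guarantees were known for unit costs ($1.393$, by
Cecchetto, Traub and Zenklusen \cite{CTZ}) and for weighted TAP ($1.49$, by
Cohen-Addad, Drygala, Klein and Svensson \cite{CDKS}). In all of these problems
the deficient cuts are represented by a tree or a cactus, and each needs one
link. In our problem there may be exponentially many deficient cuts, and they
need anywhere from $1$ to $k$ links.

Large $k$ is known to help in other ways. If all edges have cost one, there is
a guarantee of $1+\frac2k$ \cite{GGTW}. For arbitrary costs, a
$(k-O(1))$-edge connected subgraph of cost at most $\opt$ can be found
\cite{HKZ,KS}. Neither result helps here, because in the presence of zero-edges
the last few units of connectivity may account for the entire cost.

\subsection{Hardness of approximation and integrality gaps}

Take an instance of TAP and replace each tree edge by $k-1$ parallel zero-edges.
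This gives an equivalent instance of zero-one $k$-ECSS \cite{Pri}. Hence the
problem is APX-hard, with a threshold that does not depend on $k\ge2$
\cite{KKL}. By the same construction, the standard cut LP has integrality gap at
least $\frac32$ for every $k\ge2$ \cite{CKKK}. So Theorem~\ref{thm:main} needs a
stronger lower bound than the cut LP.

\subsection{Our method}

We start from the plan that Adjiashvili \cite{Adj} and Fiorini et al.\
\cite{FGKS} developed for TAP, and that was refined in \cite{GKZ,CTZ}. One cuts
the instance into pieces and combines two roundings inside the ellipsoid
method. The first rounding pays twice for links within a small part of a piece,
and the second pays twice for links between parts. To get below $\frac32$, a part
must profit from links bought by other parts, as in \cite{GKZ,CTZ,CDKS}.

Without a tree or a cactus, three new ingredients are needed. First, we cut the
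instance only along cuts whose two sides are $\lceil k/2\rceil$-edge connected,
and this makes it cheap to combine solutions. Second, we show that for large $k$
the small deficient sets can be grouped into clusters, and that the directed
covering problem of a cluster is a network flow problem. Third, we show that a
random cover of the clusters almost covers all the remaining cuts, provided that
it is suitably concentrated and the cluster size is well chosen.

Section~\ref{s:prelim} collects notation and known results, and
Section~\ref{s:outline} outlines the algorithm. Section~\ref{s:pre} has the
pre-processing. Section~\ref{s:clusters} constructs the clusters,
Section~\ref{s:cover} covers them, and Section~\ref{s:glue} covers the remaining
cuts.

\section{Preliminaries}\label{s:prelim}

\subsection{Deficient sets and volume}

For $\emptyset\ne S\subsetneq V$, let $\delta(S)$ be the set of \emph{links}
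with exactly one end in $S$, and let $d(S)$ be the number of such
\emph{zero-edges}. Put $f(S)=k-d(S)$. We call $S$ \emph{deficient} if
$f(S)\ge1$. We say that $S$ \emph{splits} $Y$ if $Y\cap S$ and $Y-S$ are both
nonempty. A graph with one node counts as $h$-edge connected for every $h$.

A \emph{fractional solution} is a vector $x\in[0,1]^L$ with
$x(\delta(S))\ge f(S)$ for all $S$. Its cost is $c(x)$. The \emph{weight} of a set
$Q$ of links is $x(Q)$, and the \emph{volume} of a node set is
$\vol(S)=\sum_{v\in S}x(\delta(v))$. Thus $\vol(V)\le2c(x)$, and
\begin{equation}\label{eq:basic}
f(S)\le x(\delta(S))\le\vol(S),\qquad\text{so that}\qquad d(S)\ge k-\vol(S).
\end{equation}
An \emph{$s$-set} is a deficient set of volume at most $s$.

To \emph{cut off} $x$ is to output a linear inequality that $x$ violates and
that the incidence vectors of all solutions satisfy. Its encoding length must be
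polynomial in that of the instance.

\subsection{Known results}

\begin{proposition}[Jain \cite{Jain}]\label{p:jain}
Any $F\subseteq L$ can be extended to a solution in polynomial time, at an extra
cost of at most $2c(z)$ for every $z\in[0,1]^{L-F}$ such that $\chi^F+z$ is a
fractional solution.
\end{proposition}

\begin{proposition}\label{p:cuts}
Let $y$ be edge capacities under which every cut has capacity at least $k$.
\begin{enumerate}[(i)]\itemsep0pt
\item For fixed $\alpha$, the cuts of capacity at most $\alpha k$ can be listed in
polynomial time \cite{NNI}.
\item There is a random spanning tree that contains each edge $e$ with
probability at most $2y_e/k$ (Tutte and Nash-Williams, see
\cite[Ch.~51]{Sch}).
\end{enumerate}
\end{proposition}

We use this with $y=1$ on $Z$ and $y=x$ on $L$.

\begin{proposition}[Edmonds and Johnson, see {\cite[Ch.~36]{Sch}}]\label{p:ej}
Let $M$ be an integer matrix in which the absolute values in each column sum to
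at most~$2$. A linear function can be minimized in polynomial time over the
integer vectors $z$ with $Mz=b$ and $l\le z\le u$.
\end{proposition}

\begin{proposition}[Duchet, Flament and Slater, see {\cite[Sec.~1.3]{BLS}}]
\label{p:helly}
Let $\mathcal F$ be a family of nonempty subsets of a finite set $Y$. Suppose
that its intersection graph is chordal and that every pairwise intersecting
subfamily has a common element. Then there is a tree on $Y$ in which every member
of $\mathcal F$ induces a subtree.
\end{proposition}

Such a tree is found as a maximum spanning tree, where the value of a pair is
the number of members containing it. The next result is a form of the
correlation gap bound \cite{ADSY}; we include the standard proof.

\begin{fact}\label{f:gap}
Let $g$ be monotone and submodular with $g(\emptyset)=0$. Let $X_1,\dots,X_m$ be
jointly distributed random sets, and let $X'_1,\dots,X'_m$ be independent, with
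$X'_i$ distributed as $X_i$. Then
$\E g(\bigcup_iX'_i)\ge(1-1/\ee)\,\E g(\bigcup_iX_i)$.
\end{fact}
\begin{proof}
Grow a set $U_t$ from $U_0=\emptyset$ by adding, for each $i$, fresh independent
copies of $X_i$ at Poisson rate one. By submodularity and monotonicity,
$\frac{d}{dt}\E g(U_t)\ge\E g(\bigcup_iX_i)-\E g(U_t)$. So $U_1$ satisfies the
bound. The expected value of $g$ is concave in the number of copies of any one
$X_i$. By Jensen's inequality we may replace the Poisson numbers of copies by
their mean, one, an index at a time.
\end{proof}

\subsection{Polynomial-time computations}

We use the equivalence of optimization and separation \cite{GLS}. In particular,
suppose that we can optimize over a $0/1$ polytope. Then, given a point, we can
either write it as a convex combination of polynomially many vertices, or find a
violated inequality whose encoding length is polynomial in the dimension.

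\section{Outline of the algorithm}\label{s:outline}

Fix $\eps>0$ such that $1/\eps$ is an integer and $\eps W$ is below a
sufficiently small absolute constant. All constants in $O(\cdot)$ are absolute.
Put
\[
s_0=1,\qquad s_{i+1}=(s_i/\eps)^{200},\qquad k_0=s_{1+(2/\eps+1)/\eps}.
\]
From now on $k\ge k_0$.

\begin{defn}
An instance with a fractional solution $x$ is \emph{well-structured} if
\begin{itemize}\itemsep0pt
\item[-] $x_e\le\frac34$ for every link $e$, and
\item[-] every deficient set $S$ with $t=x(\delta(S))\le k/\eps$ has
$\min\{\vol(S),\vol(V-S)\}\le t^3/\eps$.
\end{itemize}
\end{defn}

\noindent
\fbox{\begin{minipage}{0.97\textwidth}
\textbf{Rounding a fractional solution $x$ (outline)}:
\begin{itemize}\itemsep0pt
\item[(0)] decompose the instance into well-structured instances
(Section~\ref{s:pre}); solve those of volume at most $k_0$ by enumeration, and
apply (1)--(3) to each of the others;
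\item[(1)] choose the scales and construct the clusters
(Section~\ref{s:clusters});
\item[(2)] either cut off $x$ and stop, or cover the clusters in two ways
(Section~\ref{s:cover});
\item[(3)] extend both covers to solutions (Section~\ref{s:glue}), and keep the
cheapest solution over all choices of scales;
\item[(4)] combine the solutions of the well-structured instances.
\end{itemize}
\end{minipage}}
\medskip

\begin{theorem}\label{thm:ws}
Given a well-structured instance with link costs in $[1,3W]$, we can in
polynomial time either cut off $x$ or compute a random solution of expected cost
at most $(1.49495+O(\eps W))\,c(x)$.
\end{theorem}

Sections~\ref{s:clusters}--\ref{s:glue} prove this theorem, and
Section~\ref{s:pre} derives the next one from it. In both, the choice between the
two outcomes is deterministic.

\begin{theorem}\label{thm:round}
Given any instance with link costs in $[1,W]$ and a fractional solution $x$, we
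can in polynomial time either cut off $x$ or compute a random solution of
expected cost at most $1.495\,c(x)$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For a budget $B$, run the ellipsoid method on the fractional solutions with
$c(x)\le B$. Use Theorem~\ref{thm:round} as an additional separation routine, and
stop when it computes a solution. If $B\ge\opt$, then an optimal solution
satisfies all the inequalities generated, so the method stops with a solution.
Binary search finds a successful budget $B\le\opt$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cap}]
For $k=1$ this is the minimum spanning tree problem. Otherwise, by \cite{DKL}, the
problem is equivalent to covering all $2$-edge cuts of a cactus by links with the
same costs. Every other cut of the cactus has at least four edges. Replace each
cactus edge by $k_0$ parallel zero-edges, and apply Theorem~\ref{thm:main} with
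target connectivity $2k_0+1$.
\end{proof}

\section{Pre-processing}\label{s:pre}

We first buy every link with $x_e>\frac34$ and treat it as a zero-edge. This costs
at most $\frac43$ times the contribution of these links to $c(x)$. So assume that
$x\le\frac34$.

\subsection{Decomposing along solid cuts}

Let $h=\lceil k/2\rceil$. A cut $(S,V-S)$ is \emph{solid} if both $G[S]$ and
$G[V-S]$ are $h$-edge connected. Here all zero-edges and all links count.

\begin{lemma}\label{l:solid}
Let $S$ be deficient, let $t=x(\delta(S))$, and suppose that $S$ and $V-S$ both
have volume more than $t^3/\eps$. Then we can find a solid cut $(S^*,V-S^*)$ with
$x(\delta(S^*))\le3t$ and $d(S^*)\le k+t$, whose sides both have volume at least
$t^2/\eps$.
\end{lemma}
\begin{proof}
Put $\ex(A)=d(A)+x(\delta(A))-k+1\ge1$. Initially $\ex(S)\le t$. Suppose that the
current cut is not solid. Then one side, say $S$, has a partition $(A,A')$ with at
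most $(k-1)/2$ edges between $A$ and $A'$. Let $w$ be the weight of the links
among these edges. As $1-x_e\ge x_e/3$, these edges have total capacity at most
$(k-1)/2-w/3$. Hence
\[
\ex(A)+\ex(A')\le\ex(S)-\tfrac23w .
\]
One of the two parts, say $A$, has $\vol(A)/\ex(A)\ge\vol(S)/\ex(S)$. Replace $S$
by $A$. Then $\ex$ drops by at least one, and the ratio of volume to $\ex$ does
not drop on either side of the cut. Also $x(\delta(\cdot))+\frac32\ex(\cdot)$ does
not increase, since $x(\delta(A))\le x(\delta(S))+w$. So after at most $t$ steps we
reach a solid cut with the stated properties.
\end{proof}

While some instance in our collection is not well-structured, we find a
violating set by Proposition~\ref{p:cuts}(i) and apply Lemma~\ref{l:solid}. We
replace the instance by two instances, one with $S^*$ contracted to a node and one
with $V-S^*$ contracted. We call this a \emph{division} with parameter $t$. The
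restriction of $x$, or of a solution, is feasible for both new instances. Hence an
inequality that cuts off $x$ in one of the final instances also cuts off the
original $x$.

\begin{fact}\label{f:sumt}
The parameters of all divisions sum to at most $4\eps\vol(V)$.
\end{fact}
\begin{proof}
Let $\psi(m)=m-\sqrt{m/\eps}$, which is nonnegative for $m\ge1/\eps$. Consider a
division whose sides have volumes $a\le b$ and whose cut has weight $w\le3t$. The
new instances have volumes $a+w$ and $b+w$, and $a\ge t^2/\eps\ge1/\eps$. Since
$\sqrt a+\sqrt b-\sqrt{a+b}\ge\frac12\sqrt a$,
\[
\psi(a+b)-\psi(a+w)-\psi(b+w)\ge\tfrac12\sqrt{a/\eps}-6t\ge t/(4\eps).
\]
Now sum over the divisions.
\end{proof}

As $t\ge1$, there are at most $|L|$ divisions.

\subsection{Combining the solutions}

\begin{lemma}\label{l:gh}
Let $H$ be a $k$-edge connected graph with a node $r$. Suppose that edges are
added to $H-r$ one at a time, each across a cut that currently has fewer than $h$
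edges. Then at most $\deg_H(r)-k$ edges are added.
\end{lemma}
\begin{proof}
Let $n_i$ be the number of classes of the relation ``joined by $i$ edge-disjoint
paths'' in $H-r$. Each added edge decreases $\sum_{i=1}^h(n_i-1)$. Take a
Gomory--Hu tree of the initial graph $H-r$, and let $\lambda_1,\dots,\lambda_p$ be
its edge values that are below $h$. The initial value of the sum is
$\sum_j(h-\lambda_j)$.

Deleting these $p$ tree edges leaves $p+1$ node sets. Each has degree at least
$k$ in $H$, and every edge between two of them lies in one of the $p$ cuts. So
$(p+1)k\le2\sum_j\lambda_j+\deg_H(r)$. Since $\lambda_j\le h-1\le k-h$, we get
$\sum_j(h-\lambda_j)\le\sum_j(k-2\lambda_j)\le\deg_H(r)-k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:round}]
In each final instance $I$, raise the cost of a link by $W$ for each of its ends
that is a contracted node. Call the new costs $c_I$. Apply Theorem~\ref{thm:ws} to
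each $I$. Unless $x$ is cut off, we get solutions $F_I$. Let
$H=(V,Z\cup\bigcup_IF_I)$.

View the sides of the divisions as subsets of the original node set. By induction
on the order of the divisions, $G[Y]$ is $h$-edge connected for every side $Y$.
There is exactly one final instance $I$ in which $V-Y$ is a contracted node $r$.
The other contracted nodes of $I$ are sides properly contained in $Y$. (Each side
of a division has at least two nodes, because its volume exceeds $3t$.)

Process the sides by increasing size. While $H[Y]$ has a cut with fewer than $h$
edges, add a link of $G[Y]$ across it. Such a cut splits no smaller side contained
in $Y$, so it is a cut of $I-r$. By Lemma~\ref{l:gh}, applied to the zero-edges of
$I$ together with $F_I$, we add at most $t+|F_I\cap\delta(Y)|$ links. Here $t$ is
the parameter of the division that produced $Y$.

The final graph $H$ is $k$-edge connected. Indeed, a cut that splits both sides of
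some division has at least $2h\ge k$ edges. Any other cut survives each division
in one of the two new instances. So it is a cut of a final instance $I$, and $F_I$
covers it.

The cost of $H$ is at most $\sum_Ic_I(F_I)+2W\sum t$. A division duplicates links
of weight at most $3t$ and creates two contracted nodes. Hence
$\sum_Ic_I(x)\le c(x)+9W\sum t$. By Fact~\ref{f:sumt}, the expected cost is at most
$(1.49495+O(\eps W))c(x)\le1.495\,c(x)$.
\end{proof}

\section{Clusters}\label{s:clusters}

From now on the instance is well-structured, its link costs are in $[1,3W]$, and
$\mu=\vol(V)$.

Suppose that $\mu\le k_0$. By Proposition~\ref{p:jain}, an optimal solution has at
most $3Wk_0$ links, so we find one by enumeration. If $\opt\le c(x)$ we return it.
Otherwise the inequality ``cost $\ge\opt$'' cuts off $x$. So we assume that
$\mu>k_0$.

\subsection{Choosing the scales}

A \emph{choice of scales} is a tuple
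\[
(\sigma_1,\sigma_2,\sigma_3,\sigma_4)=(s_i,\;s_{i+2j+1},\;s_{i+2j+2},\;s_{i+2j+3}),
\]
where $i=(2/\eps+1)i'$ and $i',j\in\{0,\dots,1/\eps-1\}$. Both $k$ and $\mu$ exceed
$12\sigma_4$. A link is \emph{short} if some $\sigma_1$-set contains both of its
ends, \emph{long} if no $\sigma_4$-set does, and \emph{medium} otherwise. Let
$\theta=6\sigma_1/\eps\le\sigma_2$. The \emph{value} of a family of disjoint sets is
$\sum_S(f(S)-\theta)$. Let $D(s)$ be the largest value of a family of disjoint
$s$-sets.

\begin{fact}\label{f:scales}
Some choice of scales is \emph{good}, meaning that the medium links have weight at
most $\eps\mu$ and $D(\sigma_4)\le D(\sigma_2)+\eps\mu$.
\end{fact}
\begin{proof}
Consider the links that lie inside an $s_{i+2/\eps+1}$-set but inside no
$s_i$-set. For the $1/\eps$ values of $i'$ these sets of links are disjoint, so one
of them has weight at most $\eps\mu$. Fix that $i'$, and hence $\theta$. The
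function $D$ is nondecreasing, with values in $[0,\mu]$ by \eqref{eq:basic}. So one
of the $1/\eps$ values of $j$ works.
\end{proof}

The algorithm tries all choices. Each step below can be carried out for any
choice, and goodness is used only to bound the cost.

\subsection{Near-minimum sets}

Call a nonempty set $Y$ \emph{near-minimum} if $d(Y)\le k+2\sigma_4$ and
$\vol(Y)\le2\sigma_4$. Every $\sigma_4$-set is near-minimum. If a $\sigma_4$-set $S$
meets a near-minimum set $Y$, then submodularity and \eqref{eq:basic} give
\begin{equation}\label{eq:union}
d(Y\cup S)\le d(Y)+d(S)-d(Y\cap S)\le d(Y)+\vol(S).
\end{equation}
A family is \emph{irredundant} if each member has a node that lies in no other
member.

\begin{lemma}\label{l:near}
\begin{enumerate}[(i)]\itemsep0pt
\item No three near-minimum sets with a common node form an irredundant family.
\item A deficient set splits at most two members of a family of disjoint
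near-minimum sets.
\item Let $Y\neq\emptyset$ have $d(Y)\le k+\sigma_4$ and $\vol(Y)\le\sigma_4$. Every
family of $\sigma_4$-sets that meet $Y$ has a subfamily of at most two sets with the
same union outside $Y$.
\item An irredundant family of $\sigma_4$-sets is the union of three families of
disjoint sets.
\item For every deficient set $S$, the short links in $\delta(S)$ have weight at
most $6\sigma_1$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Checking each edge shows that
\[
d(A)+d(B)+d(C)\ge d(A\cap B\cap C)+d(A-B-C)+d(B-A-C)+d(C-A-B).
\]
If the four sets on the right were nonempty, then \eqref{eq:basic} would give
$3k+6\sigma_4\ge4k-6\sigma_4$.

(ii) If $(A,A')$ partitions a near-minimum set $Y$, then the number of zero-edges
between $A$ and $A'$ is $\frac12(d(A)+d(A')-d(Y))\ge k/2-2\sigma_4>k/3$.

(iii) Suppose that a minimal such subfamily has three members $S_1,S_2,S_3$. The sets
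$Y\cup S_i$ are near-minimum by \eqref{eq:union}, and they contradict (i).

(iv) By (iii), each member meets at most two others. So the intersection graph is
$3$-colorable.

(v) Each of these links lies inside a $\sigma_1$-set that is split by $S$. Take an
irredundant subfamily of those $\sigma_1$-sets with the same union. By (iv) and (ii)
it has at most six members.
\end{proof}

\begin{lemma}\label{l:clusters}
We can compute disjoint near-minimum sets of volume at most $2\sigma_3/\eps$, called
\emph{clusters}, and a set $J$ with $\vol(J)\le4\eps\mu$, such that every
$\sigma_3$-set is contained in a cluster or in $J$.
\end{lemma}
\begin{proof}
Let $\mathcal F$ be the family of $\sigma_3$-sets that are disjoint from all clusters
made so far. While $\mathcal F\neq\emptyset$, pick $Y_0\in\mathcal F$, and let
$Y_{i+1}$ be the union of all members of $\mathcal F$ that meet $Y_i$. Stop at the
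first $i$ with $Y_{i+1}=Y_i$ or $\vol(Y_i)\ge\sigma_3/\eps$, and make $Y_i$ a cluster.

Put $Y_{-1}=\emptyset$. A member of $\mathcal F$ that is split by $Y_i$ lies in
$Y_{i+1}-Y_{i-1}$, and it has volume at least one. So there are at most
$2\sigma_3/\eps+2$ steps. By induction, using Lemma~\ref{l:near}(iii) and
\eqref{eq:union}, each step increases both $d$ and $\vol$ by at most $2\sigma_3$. Thus
$d(Y_i)\le k+\sigma_4$ and $\vol(Y_i)\le2\sigma_3/\eps\le\sigma_4$ up to the last step,
as the induction requires.

If the cluster $Y_i$ splits a member of $\mathcal F$, then
$\vol(Y_i)\ge\sigma_3/\eps$. In this case we add $Y_{i+1}-Y_{i-1}$ to $J$. This set
contains all the split members, and its volume is at most
$4\sigma_3\le4\eps\vol(Y_i)$.
\end{proof}

\begin{lemma}\label{l:tree}
For each cluster $Y$ we can compute a tree $T_Y$ on $Y$ in which every deficient
subset of $Y$ induces a subtree.
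\end{lemma}
\begin{proof}
These subsets can be listed by Proposition~\ref{p:cuts}(i). We check the conditions of
Proposition~\ref{p:helly}. Suppose that $S_1,\dots,S_p$, $p\ge3$, are deficient
subsets of $Y$ such that two of them meet exactly when they are cyclically
consecutive, and no node lies in three of them. Checking each edge shows that
\[
\sum_id(S_i)\ge d\Big(\bigcup_iS_i\Big)+\sum_id(S_i\cap S_{i+1}).
\]
By \eqref{eq:basic} this gives $pk>(p+1)k-2\vol(Y)$, which is false. So the
intersection graph is chordal, and any three pairwise intersecting members have a
common node.

Now let $S_1,\dots,S_p$ be a minimal pairwise intersecting family with no common node.
Then $p\ge4$. For each $i$, some node lies in all the sets except $S_i$. So
$S_1\cap S_2$, $S_1\cap S_3$ and $S_2\cap S_3$ have a common node and form an
irredundant family. They are near-minimum, since
$d(S_i\cap S_j)\le2k-d(S_i\cup S_j)\le k+\vol(Y)$. This contradicts
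Lemma~\ref{l:near}(i).
\end{proof}

\subsection{Directed covers as flows}

A set $F$ of links \emph{covers} a cluster $Y$ if $|F\cap\delta(S)|\ge f(S)$ for all
nonempty $S\subseteq Y$. A link is \emph{inner} if both of its ends are in the same
cluster, and \emph{outer} otherwise.

Each link $uv$ with $u\in Y$ gives an \emph{arc} $(u,v)$ of $Y$. Thus an inner link of
$Y$ gives two \emph{inner arcs}, and an outer link with an end in $Y$ gives one
\emph{exit arc}. A \emph{directed cover} of $Y$ is a set of its arcs such that at least
$f(S)$ of them leave $S$, for all nonempty $S\subseteq Y$. The links of a directed cover
cover $Y$. Conversely, the arcs of a set of links that covers $Y$ form a directed
cover.

\begin{lemma}\label{l:flow}
There is a system of linear equations in variables $a_\alpha$, one for each arc of $Y$,
and in further nonnegative variables, with the following properties.
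\begin{enumerate}[(i)]\itemsep0pt
\item The right-hand side is integral. Each column has at most one $+1$, at most one
$-1$, and no other nonzero entry. The column of an exit arc has a single nonzero entry,
$+1$.
\item A vector $a$ with entries in $[0,1]$ extends to a solution of the system if and
only if, for all nonempty $S\subseteq Y$, the arcs leaving $S$ have total $a$-value at
least $f(S)$. If $a$ is integral, then the extension can be chosen integral.
\end{enumerate}
\end{lemma}
\begin{proof}
The \emph{items} are the inner arcs $\alpha$, of size $a_\alpha$, and two copies of each
zero-edge inside $Y$, of constant size $a_\alpha=1$. An item must be distributed over the
nodes and edges $o$ of the path of $T_Y$ between its ends; $z_{\alpha,o}$ is the amount
placed on $o$. With slack variables $r_o$, the system is
\begin{align*}
\textstyle\sum_oz_{\alpha,o}-a_\alpha&=0&&\text{for each item }\alpha,\\
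\textstyle-\sum_\alpha z_{\alpha,o}-r_o&=-k&&\text{for each edge $o$ of }T_Y,\\
\textstyle a(\text{arcs with tail }v)-\sum_\alpha z_{\alpha,v}-r_v&=k-d(v)&&\text{for each }v\in Y.
\end{align*}
Property (i) is clear. For fixed $a$ this is a transportation problem. Each tree edge
has capacity $k$, and node $v$ has capacity $a(\text{arcs with tail }v)+d(v)-k$. A union
of paths is a disjoint union of subtrees. So by Hall's theorem the problem is solvable
exactly when every subtree $S$, including each single node, has capacity at least the
total size of the items inside it.

Let $\mathrm{out}(S)$ be the $a$-value of the arcs leaving $S$. The capacity of $S$
minus the size of the items inside $S$ equals
\[
k(|S|-1)+\mathrm{out}(S)+d(S)-k|S|=\mathrm{out}(S)-f(S).
\]
Sets that do not induce subtrees have $f(S)\le0$ by Lemma~\ref{l:tree}. This proves
(ii).
\end{proof}

\begin{lemma}\label{l:moves}
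Let $A$ and $A'$ be directed covers of $Y$. We can partition $A\triangle A'$ into sets,
called \emph{moves}, such that $A\triangle M$ is a directed cover for every union $M$ of
moves. Each move has at most one exit arc from $A$ and at most one from $A'$.
\end{lemma}
\begin{proof}
Add the negated sum of all rows as a root row. The matrix becomes the incidence matrix of
a network in which all exit columns leave the root. Extend $A$ and $A'$ to integer
solutions. Their difference is a circulation, so it is a sum of simple cycles that agree
with it in sign. Adding any subset of the cycles to the first solution gives a solution.
A simple cycle uses at most two columns at the root, and if both are exit columns then
their signs are opposite. The moves are the sets of arcs of $Y$ on the cycles.
\end{proof}

\subsection{Penalized links}\label{s:penalty}

The following sets are needed in Section~\ref{s:glue}. Let $\mathcal S$ be a family of
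largest value among the families of disjoint $\sigma_2$-sets that lie inside clusters. A
cluster contains at most $2\sigma_3/\eps$ disjoint deficient sets, so $\mathcal S$ can be
found by enumeration. Its members have $f(S)\ge\theta$, so $|\mathcal S|\le\mu/\theta$.
Let $L_0$ consist of the medium links and the short links in
$\bigcup_{S\in\mathcal S}\delta(S)$. For good scales,
\begin{equation}\label{eq:S}
\text{value}(\mathcal S)\ge D(\sigma_2)-\vol(J)\ge D(\sigma_4)-5\eps\mu,
\qquad x(L_0)\le\eps\mu+6\sigma_1|\mathcal S|\le2\eps\mu,
\end{equation}
by \eqref{eq:basic} and Lemmas~\ref{l:clusters} and~\ref{l:near}(v). Define
$c'_e=c_e+36W$ for $e\in L_0$, and $c'_e=c_e$ otherwise. Let $\Cin$ and $\Cout$ be the
sums of $c'_ex_e$ over the inner and the outer links, respectively.

\section{Cluster covering}\label{s:cover}

Let $N=2\sigma_3/\eps^2$.

\begin{defn}
A random set $F$ of links is \emph{admissible} if
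\begin{itemize}\itemsep0pt
\item[(A1)] the clusters not covered by $F$ have expected total volume at most $\eps\mu$,
and
\item[(A2)] for every set $Q$ of outer links and all $0\le\lambda\le\frac1{2N}$,
\[
\E\exp(-\lambda|F\cap Q|)\le\exp\big(-\lambda(1-2\lambda N)\,x(Q)\big).
\]
\end{itemize}
\end{defn}

We give two ways of producing an admissible set. Both use the inequality
$\ee^z\le1+z+z^2$ for $|z|\le1$. It shows that a random variable $U\in[0,b]$ satisfies
\begin{equation}\label{eq:mgf}
\E\,\ee^{-\lambda U}\le\exp(-\lambda(1-\lambda b)\,\E U)\qquad(0\le\lambda\le1/b).
\end{equation}

\subsection{Paying once for outer links}

\begin{proposition}\label{p:first}
We can either cut off $x$ or sample an admissible set $F$ with
$\E c'(F)\le2\Cin+\Cout+4\eps\,c'(x)$.
\end{proposition}
\begin{proof}
A \emph{configuration} is a union of directed covers, one for each cluster. A link between
two clusters is \emph{broken} in a configuration if exactly one of its two arcs is present.
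Let $\mathcal P$ be the convex hull of the configurations with no broken link.

Take the systems of Lemma~\ref{l:flow} for all clusters, and identify the two variables of
each link between two clusters. Every column still has at most two nonzero entries, each
$\pm1$. So we can optimize over $\mathcal P$ by Proposition~\ref{p:ej}.

Let $\hat x$ give each arc the $x$-value of its link. If $x$ is the incidence vector of a
solution, then $\hat x\in\mathcal P$. So we either cut off $x$ or write
$\hat x=\sum_{i=1}^m\pi_i\chi^{A_i}$, a convex combination of configurations with no
broken link. Let $\gamma_i$ be the $c'$-cost of the links between two clusters that are used
by $A_i$. Number the configurations so that $\gamma_1\le\dots\le\gamma_m$.

\medskip\noindent\textbf{Merging.}
We merge the $A_i$ by short random exchanges, following the idea of Chekuri, Vondr\'ak and
Zenklusen \cite{CVZ}. Put $\Pi_i=\pi_1+\dots+\pi_i$ and $B_1=A_1$. Given $B_{i-1}$, partition
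$B_{i-1}\triangle A_i$ into moves by Lemma~\ref{l:moves}. For each link between two clusters
that has both arcs in $B_{i-1}\triangle A_i$, \emph{tie} the two moves containing these arcs.
A move has at most two ties, so the ties form paths and cycles.

On a path, delete every $(1/\eps)$th tie, with a random offset. On a cycle with $\ell$ ties,
delete $\lfloor\eps\ell\rfloor$ ties at spacing $1/\eps$, with a random start. Each tie is
deleted with probability at most $\eps$. Call the remaining components \emph{segments}. A
segment has at most $4/\eps\le N$ exit arcs.

Obtain $B_i$ from $B_{i-1}$ by applying each segment independently with probability
$\beta=\pi_i/\Pi_i$. Then $B_i$ is a configuration, and
$\Pi_i\,\E\chi^{B_i}=\sum_{j\le i}\pi_j\chi^{A_j}$. Let $F$ consist of the links with an arc in
$B_m$. Add each link with no end in a cluster independently with probability $x_e$. The set $F$
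covers all clusters, so (A1) holds.

\medskip\noindent\textbf{Cost.}
Let $b_i$ be the expected $c'$-cost of the links broken in $B_i$. Since
$\E\chi^{B_m}=\hat x$, we have $\E c'(F)\le2\Cin+\Cout+b_m$. A link that is broken in $B_{i-1}$
stays broken with probability $1-\beta$. Any other link can break only if it has a tie, and then
it breaks with probability at most $2\eps\beta$. A link with a tie has both arcs in $A_i$ or both
in $B_{i-1}$. By our numbering, these links have expected cost at most $2\gamma_i$. Hence
$\Pi_ib_i\le\Pi_{i-1}b_{i-1}+4\eps\pi_i\gamma_i$, and so $b_m\le4\eps\,c'(x)$.

\medskip\noindent\textbf{Property (A2).}
The independently added links are handled by \eqref{eq:mgf}. So assume that every link of $Q$ has
an exit arc, and fix one such arc for each link. Let $g(B)$ count the fixed arcs in $B$. Then
$|F\cap Q|\ge g(B_m)$.

Condition on $B_{i-1}$ and the segments. Suppose that segment $s$ changes $g$ by $\Delta_s$. Then
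$\Pi_ig(B_i)$ equals $\Pi_{i-1}g(B_{i-1})+\pi_ig(A_i)$ plus a sum of independent terms of mean zero
and absolute value at most $N$. Their total variance is
\[
\pi_i\Pi_{i-1}\sum_s\Delta_s^2\le N\pi_i\big(\Pi_{i-1}g(B_{i-1})+g(A_i)\big).
\]
So $\Phi_i(\lambda)=\E\exp(-\lambda\Pi_ig(B_i))$ satisfies
\[
\Phi_i(\lambda)\le\Phi_{i-1}\big(\lambda(1-\lambda N\pi_i)\big)\,
\exp\big(-\lambda(1-\lambda N)\pi_ig(A_i)\big).
\]
Iterate this from $i=m$. As $\sum_i\pi_i=1$, the argument stays in
$[\lambda(1-\lambda N),\lambda]$. Hence
$\Phi_m(\lambda)\le\exp(-\lambda(1-\lambda N)^2x(Q))$, which gives (A2).
\end{proof}

\subsection{Leaders and followers}

The second rounding pays little more than once for inner links, and less than twice for outer
links. The saving on outer links comes from the next lemma. Give each arc the $c'$-cost of its
link. For a set $O$ of exit arcs of a cluster $Y$, let $\kappa_Y(O)$ be the minimum cost of a
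directed cover of $Y$ when the arcs in $O$ are free. By Lemma~\ref{l:flow} this is a minimum-cost
flow problem.

\begin{lemma}\label{l:super}
The function $\kappa_Y(\emptyset)-\kappa_Y(\cdot)$ is monotone and submodular.
\end{lemma}
\begin{proof}
Monotonicity is clear. Let $A$ be optimal for $O_1\cup O_2$, and let $A'$ be optimal for
$O_1\cap O_2$. Partition $A\triangle A'$ into moves. Obtain $A_1$ from $A'$ by applying the moves
that contain an arc of $A\cap(O_1-O_2)$. Obtain $A_2$ from $A'$ by applying all the other moves.
Then $\chi^{A_1}+\chi^{A_2}=\chi^A+\chi^{A'}$ and $A\cap(O_1-O_2)\subseteq A_1$. Since no move has
two exit arcs from $A$, also $A\cap(O_2-O_1)\subseteq A_2$. Using $A_1$ for $O_1$ and $A_2$ for
$O_2$ gives
$\kappa_Y(O_1)+\kappa_Y(O_2)\le\kappa_Y(O_1\cup O_2)+\kappa_Y(O_1\cap O_2)$.
\end{proof}

\begin{proposition}\label{p:second}
We can either cut off $x$ or sample an admissible set $F$ with
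$\E c'(F)\le\frac87\Cin+1.83981\,\Cout+2\eps\,c'(x)$.
\end{proposition}
\begin{proof}
Let $L_{YY'}$ be the set of links between clusters $Y$ and $Y'$. An ordinary \emph{state} of $Y$ is
a pair $(K_Y,K^\circ_Y)$. Here $K_Y$ is a set of at most $N$ links, each with an end in $Y$, that
covers $Y$, and $K^\circ_Y\subseteq K_Y$ is a set of links to other clusters. There is also an
\emph{overflow} state, in which $K_Y=K^\circ_Y=\emptyset$.

We look for a distribution on the states of each cluster such that
\begin{enumerate}[(a)]\itemsep0pt
\item $N\cdot\Pr[Y\text{ overflows}]\le\vol(Y)$;
\item $K^\circ_Y\cap L_{YY'}$ and $K^\circ_{Y'}\cap L_{YY'}$ have the same distribution;
\item $p_Y(e)\le x_e$ for all $e$, and $p_Y(e)+p_{Y'}(e)-p^\circ(e)\le x_e$ for $e\in L_{YY'}$.
\end{enumerate}
Here $p_Y(e)=\Pr[e\in K_Y]$ and $p^\circ(e)=\Pr[e\in K^\circ_Y]$. This is a linear system of
polynomial size whose right-hand side is affine in $x$.

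The system is feasible when $x$ is the incidence vector of a solution $O$. Indeed, let $Y$ overflow
if more than $N$ links of $O$ have an end in $Y$. Otherwise let $K_Y$ be the set of these links, and
let $K^\circ_Y$ consist of those that go to other clusters that do not overflow. So by Farkas' lemma
we either cut off $x$ or find the distributions. By (a), a cluster overflows with probability at
most $\eps$.

\medskip\noindent\textbf{Sampling.}
The set $F$ consists of the links bought in the following steps.
\begin{enumerate}[(1)]\itemsep0pt
\item Each cluster independently becomes a \emph{follower} with probability $\frac17$, and a
\emph{leader} otherwise. Each leader $Y$ independently draws a state and buys $K_Y$.
\item For each outer link $e$ with an end in a leader, choose one such leader $Y$ as its
\emph{owner}, by a fixed rule, and put $r_e=(x_e-p_Y(e))/(1-p_Y(e))$. For the other outer links put
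$r_e=x_e$. Buy a set $I$ that contains each outer link $e$ independently with probability $r_e$.
\item Each follower buys the links of a cheapest directed cover, where the exit arcs of links bought
in (1) and (2) are free.
\end{enumerate}

\noindent\textbf{Admissibility.}
Only a leader that overflows can be uncovered, so (A1) holds. For (A2), fix the set of leaders. Count
a link of $Q$ only if it lies in $I$ or in the set $K_Y$ of its owner. This has probability exactly
$x_e$. Given the states, the count is a sum of independent variables in $[0,1]$. Its conditional
mean is a nonnegative constant plus independent terms in $[0,N]$, one for each leader. Two
applications of \eqref{eq:mgf} give the bound $\exp(-\lambda(1-\lambda)(1-\lambda N)x(Q))$, and (A2)
follows.

\medskip\noindent\textbf{Cost of a follower.}
Fix the set of leaders and a follower $Y$. Identify the outer links at $Y$ with their exit arcs. Let
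$\Cin^Y$ and $\Cout^Y$ be the contributions to $\Cin$ and $\Cout$ of the links with an end in $Y$. By
Lemma~\ref{l:flow} and the integrality of flows, $\kappa_Y(\emptyset)\le2\Cin^Y+\Cout^Y$.

For the analysis, draw a state of $Y$. Put $X_{Y'}=K^\circ_Y\cap L_{YY'}$ for each leader $Y'$. For
each outer link $e$ at $Y$, put $X_e=\{e\}$ if $e$ lies in $K_Y$ but in no $X_{Y'}$, and
$X_e=\emptyset$ otherwise. The union $X$ of all these sets consists of the outer links of $K_Y$.
Unless $Y$ overflows, the arcs of $K_Y$ form a directed cover. Hence
\[
\E\kappa_Y(X)\le2\Cin^Y+\eps\,\kappa_Y(\emptyset).
\]
Compare these sets with the sets $K^\circ_{Y'}\cap L_{YY'}$ and $I\cap\{e\}$, which are independent
and are bought in (1) and (2). By (b), $K^\circ_{Y'}\cap L_{YY'}$ is distributed as $X_{Y'}$. If $e$
goes to a leader $Y'$, then (c) gives
\[
\Pr[X_e\ne\emptyset]=p_Y(e)-p^\circ(e)\le x_e-p_{Y'}(e)\le r_e.
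\]
Otherwise $\Pr[X_e\neq\emptyset]\le x_e=r_e$. So by Fact~\ref{f:gap} and Lemma~\ref{l:super}, the
expected cost of $Y$ in step (3) is at most
\[
\tfrac1\ee\,\kappa_Y(\emptyset)+\big(1-\tfrac1\ee\big)\E\kappa_Y(X)
\le2\Cin^Y+\tfrac1\ee\,\Cout^Y+\eps\,\kappa_Y(\emptyset).
\]

\noindent\textbf{Total cost.}
The terms $\eps\kappa_Y(\emptyset)$ sum to at most $2\eps\,c'(x)$. We count the other charges in
multiples of $c'_ex_e$. An inner link is charged $1$ in a leader and $2$ in a follower, so $\frac87$
on average. A link between two clusters is charged at most $2$, $1+\frac1\ee$ or $1+\frac2\ee$,
according as zero, one or two of them are followers. The average is
\[
\frac{36\cdot2+12(1+1/\ee)+(1+2/\ee)}{49}=\frac{85+14/\ee}{49}<1.83981 .
\]
Any other outer link is charged at most $1+\frac1\ee$.
\end{proof}

\section{The gluing step}\label{s:glue}

In the last step we extend $F$ to a solution by Proposition~\ref{p:jain}. This section shows that
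the extension is cheap. All objects constructed here serve only the analysis.

\begin{proposition}\label{p:glue}
Suppose that the scales are good and $F$ is admissible. Then the expected cost of extending $F$ is at
most $36W\,\E|F\cap L_0|+O(\eps W)\mu$.
\end{proposition}

Let $U$ be the union of the clusters that $F$ does not cover. Deficient sets of volume at most
$\sigma_3$ are covered by $F$, unless they lie in $J\cup U$. Sets of volume above $\sigma_4$ will be
handled by concentration. The sets in between are too small for that, and there we use the choice of
scales.

\subsection{Sets of intermediate volume}

\begin{lemma}\label{l:mid}
There is a set $P$ of long links outside $F$, with
$|P|\le15\eps\mu+3\vol(U)+6|F\cap L_0|$, such that the following holds. For every deficient set $X$
with $\sigma_3<\vol(X)\le\sigma_4$, the number of long links of $F\cup P$ in $\delta(X)$ is at least
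\[
r(X)=f(X)-x(\text{medium links in }\delta(X))-\eps\,x(\delta(X)).
\]
\end{lemma}
\begin{proof}
The instance is well-structured, so each such $X$ has $x(\delta(X))>(\eps\sigma_3)^{1/3}$. Hence
$\eps\,x(\delta(X))\ge\theta+2\sigma_2+1$. In particular, by Lemma~\ref{l:near}(v), the long links in
$\delta(X)$ have weight at least $r(X)$. So the set of all long links outside $F$ meets the
requirements. Let $P$ be a minimal subset that meets them.

Write $\ell(X)$ for the number of long links of $F$ in $\delta(X)$. By minimality, each $e\in P$ lies
in $\delta(X)$ for some such set $X$ with
\begin{equation}\label{eq:witness}
|P\cap\delta(X)|<r(X)+1-\ell(X)\le f(X)-\theta-2\sigma_2-\ell(X).
\end{equation}
Take an irredundant subfamily of these sets with the same union. Each $e\in P$ has an end in a member
$X$. Since $e$ is long, it lies in $\delta(X)$. By Lemma~\ref{l:near}(iv), there is a family
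$\mathcal X$ of disjoint sets satisfying \eqref{eq:witness} with
$|P|\le3\sum_{X\in\mathcal X}|P\cap\delta(X)|$.

Add to $\mathcal X$ the members of $\mathcal S$ that are disjoint from all its members. The resulting
family has value at most $D(\sigma_4)\le\text{value}(\mathcal S)+5\eps\mu$, by \eqref{eq:S}. Each $X$
splits at most two members of $\mathcal S$, and these have $f(S)\le\sigma_2$. Therefore
\[
\sum_{X\in\mathcal X}(f(X)-\theta)\le5\eps\mu+
\sum_{X\in\mathcal X}\Big(2\sigma_2+\sum_{S\in\mathcal S,\,S\subseteq X}f(S)\Big).
\]
A long link has at most one end in $X$, so $\ell(X)\ge\sum_{S\in\mathcal S,\,S\subseteq X}\ell(S)$.
With \eqref{eq:witness} we get
\[
\sum_{X\in\mathcal X}|P\cap\delta(X)|\le5\eps\mu+\sum_{S\in\mathcal S}\max\{0,f(S)-\ell(S)\}.
\]
If $S$ lies in a covered cluster, then $f(S)-\ell(S)\le|F\cap L_0\cap\delta(S)|$. Otherwise
$S\subseteq U$ and $f(S)\le\vol(S)$. So the last sum is at most $2|F\cap L_0|+\vol(U)$.
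\end{proof}

\subsection{Sets of large volume}

A union bound over all cuts would need $k$ to grow with $|V|$. We use local tests instead, and we
pay only for the tests that fail.

\begin{lemma}\label{l:large}
There is a vector $\rho\in[0,1]^L$, depending on $F$, with $\E\rho_e\le\eps$ for all $e$, such that
the following holds. If $X$ is deficient, $t=x(\delta(X))\le k/\eps$, and both $X$ and $V-X$ have
volume above $\sigma_4$, then
\[
|F\cap\delta(X)|+\sum_{e\in\delta(X)-F}\rho_ex_e\ge(1-3\eps)t .
\]
\end{lemma}
\begin{proof}
Draw a spanning tree $\tau$ as in Proposition~\ref{p:cuts}(ii), independently of $F$. Order the nodes
by a depth-first traversal of $\tau$. List the ends of the outer links with $x_e>0$ in this order,
giving each end of $e$ the weight $x_e$. To \emph{chop} a list is to divide it into consecutive parts
of weight in $[1,2)$, except that the last part may be lighter. Chop our list into \emph{cells}.

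\medskip\noindent\textbf{The tests.}
Let $T=(\eps\sigma_4)^{1/3}\ge(\sigma_3/\eps)^{66}$ and $j=5/\eps^2$. For each power of two $s>T/2$,
put $\Gamma=8s^3/\eps$ and $\Delta=\eps s/j^2$. Consider any run of at most $\Gamma+1$ consecutive
cells. Sort its ends by the position of the opposite end of the link, and chop the sorted list into
at most $2\Gamma+3$ \emph{pieces}. The set $Q$ of links in a sequence of consecutive pieces is an
\emph{$s$-test} if $x(Q)\le2s$. The test \emph{fails} if $|F\cap Q|<x(Q)-\Delta$.

By (A2) with $\lambda=\Delta/(8Ns)$ and Markov's inequality, an $s$-test fails with probability at
most
\[
\exp\Big(-\frac{\Delta^2}{16Ns}\Big)=\exp\Big(-\frac{\eps^{12}s}{20000\,\sigma_3}\Big)\le\ee^{-\sqrt s}.
\]
A link belongs to $O(\Gamma^4)=O(s^{16})$ of the $s$-tests. Let $R_\tau$ be the union of all failed
tests. For every $\tau$, a given link lies in $R_\tau$ with probability at most
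$\sum_{s>T/2}O(s^{16})\ee^{-\sqrt s}\le\eps$. For fixed $F$, define $\rho_e=\Pr_\tau[e\in R_\tau]$.

\medskip\noindent\textbf{Covering a cut by tests.}
Fix $F$ and $X$. The instance is well-structured, so we may assume that
$\sigma_4<\vol(X)\le t^3/\eps$. Then $t>T$. Choose $s$ with $s\le t<2s$, so that $\vol(X)\le\Gamma$.
The expected number of edges of $\tau$ in the cut is at most $2(k+t)/k\le4/\eps$. With probability at
least $1-\eps$ the number is at most $4/\eps^2$. In that case each of $X$ and $V-X$ consists of at
most $j$ intervals of the order. Consider such a tree.

The set $X$ splits at most two clusters, so the inner links in $\delta(X)$ have weight at most
$4\sigma_3/\eps$. For each interval of $X$, take the run of cells that lie entirely within it. This
omits weight at most $4$. For each interval of $V-X$, take the pieces of that run whose opposite ends
all lie in this interval. This again omits weight at most $4$. We obtain at most $j^2$ disjoint
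$s$-tests contained in $\delta(X)$. Their total weight is at least
$t-4\sigma_3/\eps-8j^2\ge(1-\eps)t$.

Each test $Q$ has $|F\cap Q|+x((Q\cap R_\tau)-F)\ge x(Q)-\Delta$, whether it fails or not. Summing
gives $|F\cap\delta(X)|+x((\delta(X)\cap R_\tau)-F)\ge(1-2\eps)t$. Averaging over $\tau$ proves the
lemma.
\end{proof}

\subsection{Completing the analysis}

\begin{proof}[Proof of Proposition~\ref{p:glue}]
Take $P$ and $\rho$ from Lemmas~\ref{l:mid} and~\ref{l:large}. Raise $\rho_e$ to $1$ for all medium
links and all links with an end in $J\cup U$. Then $\E\sum_e\rho_ex_e=O(\eps)\mu$. Put $F^+=F\cup P$.
We claim that every deficient set $X$, with $t=x(\delta(X))$, satisfies
\begin{equation}\label{eq:almost}
|F^+\cap\delta(X)|+\sum_{e\in\delta(X)-F^+}\rho_ex_e\ge f(X)-3\eps t .
\end{equation}
This is trivial if $t>k/\eps$. Otherwise, let $X$ be the side of smaller volume. If
$\vol(X)\le\sigma_3$, then either $X$ lies in a covered cluster, or $X\subseteq J\cup U$ and the left
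side is at least $t$. If $\sigma_3<\vol(X)\le\sigma_4$, then Lemma~\ref{l:mid} applies. The remaining
case follows from Lemma~\ref{l:large}.

Put $z_e=1$ on $P$, and $z_e=(\rho_e+12\eps)x_e\le1$ on $L-F^+$. Suppose that
$|F^+\cap\delta(X)|<f(X)$. Since $f(X)\le t$ and $x\le\frac34$, the links of $\delta(X)-F^+$ have
weight at least $t/4$. So the term $12\eps x$ supplies the amount $3\eps t$ that is missing in
\eqref{eq:almost}. Thus $\chi^F+z$ is a fractional solution.

By Proposition~\ref{p:jain}, the extension costs at most $6W\sum_ez_e$. By Lemma~\ref{l:mid} and (A1),
$\E\sum_ez_e\le6\,\E|F\cap L_0|+O(\eps)\mu$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ws}]
For every choice of scales, run Propositions~\ref{p:first} and~\ref{p:second}. Unless $x$ is cut off,
extend each sampled set to a solution and return the cheapest.

Consider a good choice of scales. By Proposition~\ref{p:glue} and the definition of $c'$, an
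admissible set $F$ leads to a solution of expected cost at most $\E c'(F)+O(\eps W)\mu$. Average the
bounds of Propositions~\ref{p:first} and~\ref{p:second} with coefficients $0.4107$ and $0.5893$. We
have
\[
0.4107\cdot2+0.5893\cdot\tfrac87<1.49495,\qquad 0.4107+0.5893\cdot1.83981<1.49495 .
\]
Finally, $\Cin+\Cout=c'(x)\le c(x)+72\eps W\mu$ by \eqref{eq:S}, and $\mu\le2c(x)$. So the cheaper of
the two solutions has expected cost at most $(1.49495+O(\eps W))\,c(x)$.
\end{proof}

\end{document}
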